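# Bounded cohomological induction for arbitrary cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hartnick and Sarti proved an induction isomorphism for the bounded cohomology of transverse groupoids, assuming unimodularity, an invariant probability measure and integrability. We extend induction to every cocycle from a discrete measured groupoid to a locally compact second countable group $G$, with arbitrary coefficient modules. The induction map is always a split isometric injection, in every degree. It is an isomorphism when the skew product is amenable, which covers all cross sections of all nonsingular actions. It follows that $H^\bullet_{cb}(G)$ always embeds in the bounded cohomology of the underlying discrete group, that group epimorphisms induce injections in bounded cohomology in all degrees, and that $H^n_b(F_2;\mathbb R)$ is infinite-dimensional for every $n\ge2$.

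## 1. Introduction

Throughout, $G$ is a locally compact second countable group, and $G^\delta$ is its underlying discrete group.

### 1.1. Previous results

Let $G$ be unimodular, let $(X,\mu)$ be a probability measure preserving (pmp) $G$-space, and let $Y\subset X$ be a cross section with locally integrable hitting time process. For the transverse groupoid $\mathcal G=(G\ltimes X)|_Y$, Hartnick and Sarti [HS, Theorem 1] construct an isometric isomorphism
$$H^\bullet_{cb}(G;L^\infty(X))\cong H^\bullet_{mb}(\mathcal G;\mathbb R).$$
They deduce that $H^\bullet_{cb}(G;\mathbb R)\to H_b^\bullet(G^\delta;\mathbb R)$ is injective, provided $G$ has such a system with discrete return time set.

Their theorem extends the induction theorem for lattices [BM, Mo] and is related to that of Monod and Shalom for measure equivalence [MS]. Sarti and Savini developed bounded cohomology of measured groupoids [SS1] and its computation on amenable spaces [SS2]. Later they showed that $\mathcal G$ and $G\ltimes X$ are similar groupoids, under the hypotheses above together with ergodicity [SS3].

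The map $\mathcal G\to G$ in these results behaves like the inclusion of a discrete subgroup. Much less was known for maps with a large kernel or a dense image, even when $\mathcal G$ is a group.

* An epimorphism of discrete groups induces an injection on $H^2_b$ (Bouarich [Bo]), which is isometric (Huber). Injectivity in all degrees is a well-known open question; see [MR, Example 4.1.2].
* Farre [Fa] proved that dense representations into $\mathrm{PSL}_n(\mathbb C)$ preserve the seminorm of the degree three Borel class.
* The space $H^n_b(F_2;\mathbb R)$ is infinite-dimensional for $n=2$ (Brooks, Mitsumatsu) and $n=3$ (Soma). Non-vanishing for $n=4$ was announced in a 2025 preprint of Kastenholz, but this case is still listed as open in [BF] (November 2026). That paper also surveys and extends the many vanishing results for cup products.

### 1.2. New results

Let $(\mathcal G,\nu)$ be a discrete measured groupoid with unit space $Y$, where $\nu$ is only assumed quasi-invariant. Let $\pi:\mathcal G\to G$ be a *cocycle*, that is, a Borel homomorphism. On $\Omega=G\times Y$ there are commuting actions
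$$\gamma\cdot(g,s\gamma)=(\pi(\gamma)g,t\gamma),\qquad k\cdot(g,y)=(gk^{-1},y)\qquad(\gamma\in\mathcal G,\ k\in G).$$
The first is the *skew product*. The *Mackey range* of $\pi$ is the nonsingular $G$-space $X$ with $L^\infty(X)=L^\infty(\Omega)^{\mathcal G}$. For a transverse groupoid it is the original space $X$.

Call a linear map of seminormed spaces a *split isometric injection* if it has norm at most one and has a linear left inverse of norm at most one. Such a map is injective and preserves seminorms.

**Theorem A.** *Let $\pi:\mathcal G\to G$ be any cocycle, $X$ its Mackey range, and $E$ any coefficient $G$-module. For every $n\geq 0$ there is a canonical map*
$$I:H^n_{cb}(G;L^\infty(X,E))\longrightarrow H^n_{mb}(\mathcal G;\pi^*E)$$
*with the following properties.*

**(a)** *$I$ is a split isometric injection. If the measure class of $X$ contains an invariant probability measure, the resulting map $H^n_{cb}(G;E)\to H^n_{mb}(\mathcal G;\pi^*E)$ is one as well.*

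**(b)** *If the skew product is amenable, $I$ is an isometric isomorphism.*

**(c)** *In particular, let $X$ be any nonsingular $G$-space, and let $Y\subset X$ be a Borel set such that $\{g:gx\in Y\}$ is countable and non-empty for every $x$. Then, for the transverse measure class on $Y$,*
$$H^n_{cb}(G;L^\infty(X,E))\cong H^n_{mb}((G\ltimes X)|_Y;E)\quad\text{isometrically.}$$

Part (c) removes unimodularity, invariance of the measure, integrability and local finiteness from [HS, Theorem 1], and allows coefficients. The main contribution is part (a), which has no hypothesis on the cocycle. Surjectivity cannot hold in that generality, as the map $F_2\to\{e\}$ shows.

**Corollary B.** *A continuous homomorphism $H\to G$ with dense image, where $H$ is any topological group, induces a split isometric injection $H^n_{cb}(G;E)\to H^n_{cb}(H;E)$ for every $n$ and every coefficient $G$-module $E$. In particular this holds for $G^\delta\to G$.*

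Thus the discretization result of [HS] holds unconditionally. For epimorphisms of discrete groups we give a short direct proof, valid in any cardinality (Theorem 2.2). This answers the question recalled above. It also shows that quotients of boundedly acyclic groups are boundedly acyclic, a problem stated in [FLM, Section 4].

Write $\overline H{}^n_b$ for the quotient of $H^n_b$ by the classes of seminorm zero.

**Corollary C.** *For every $n\ge2$, the space $\overline H{}^n_b(F_2;\mathbb R)$ has the dimension of the continuum. The same holds for every countable acylindrically hyperbolic group. For $n\ge4$, cup products of classes of degrees two and three already span an infinite-dimensional subspace of $\overline H{}^n_b(F_2;\mathbb R)$.*

**Corollary D.** *Let $\mathcal R$ be an ergodic pmp countable equivalence relation that is treeable and not hyperfinite. Then $H^n_{mb}(\mathcal R;\mathbb R)$ is infinite-dimensional for all $n\ge2$. This applies to the transverse groupoid of every free ergodic integrable transverse $\mathrm{PSL}_2(\mathbb R)$-system.*

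### 1.3. Method

An epimorphism $\Gamma\to Q$ need not split, but it always has a multiplicative section with values in the convolution semigroup of *means* on $\Gamma$. Bounded cochains can be evaluated on means, so such a section is enough (Section 2).

For a non-discrete target this procedure need not give measurable cochains. We therefore prove a version for discrete measured groupoids (Section 4). We prove (b) and (c) by averaging (Section 5), and then use (c) to replace $G$ by a discrete groupoid (Section 6).

The convolution of means is the Arens product. Extending cochains to biduals one variable at a time is classical in Hochschild cohomology (Johnson, Kadison and Ringrose). The use of minimal left ideals goes back to Ellis, and their degeneracy in the convex setting is known; see for instance [CG]. Lemma 5.1 generalizes the transfer isomorphism of [HS].

## 2. Lifting a group to means

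**Lemma 2.1.** *Let $Q$ be a group, and let $(M_\sigma)_{\sigma\in Q}$ be non-empty subsets of a semigroup with $M_\sigma M_\tau\subset M_{\sigma\tau}$. Suppose that $M_e$ is a compact convex subset of a Hausdorff locally convex space, and that $x\mapsto xy$ is continuous and affine on $M_e$ for each $y\in M_e$.*

*Then every non-empty left ideal $J$ of $M_e$ contains an element $p$ such that each set $pM_\sigma p$ is a single point $p_\sigma$. Moreover $p_e=p$ and $p_\sigma p_\tau=p_{\sigma\tau}$.*

*Proof.* For $y\in M_e$, the set $M_ey$ is a compact convex left ideal. Hence, by Zorn's lemma, $J$ contains a minimal non-empty closed left ideal $L$. Minimality gives $L=M_ey$ for all $y\in L$, so $L$ is convex.

Fix $y\in L$. By the Markov–Kakutani theorem, the continuous affine self-map $x\mapsto xy$ of $L$ has a fixed point. Its fixed points form a closed left ideal, which must be $L$. Thus
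$$xy=x\qquad\text{for all }x,y\in L.$$
Choose $p\in L$. Then $p^2=p$, and $pmp=p$ for all $m\in M_e$, because $mp\in L$.

Let $x,x'\in pM_\sigma p$, and choose $y\in pM_{\sigma^{-1}}p$. Both $xy$ and $yx'$ lie in $pM_ep=\{p\}$. Therefore $x=xp=xyx'=px'=x'$. Finally, $p_\sigma p_\tau\in pM_{\sigma\tau}p$. ∎

**Theorem 2.2.** *Let $\phi:\Gamma\to Q$ be an epimorphism of discrete groups, and let $E$ be the dual of an isometric Banach $Q$-module. Then $\phi^*:C_b^\bullet(Q;E)\to C^\bullet_b(\Gamma;E)$ has a left inverse which is a cochain map of norm at most one.*

*Proof.* Write a mean $m$ on $\ell^\infty(\Gamma)$ as $\int f(x)\,dm(x)$. Define
$$\int f\,d(mm')=\int\!\Big(\int f(xy)\,dm'(y)\Big)dm(x).$$
This product is associative, and it is affine and weak\* continuous in $m$. Let $M_\sigma$ be the set of means giving mass one to $\phi^{-1}(\sigma)$. Lemma 2.1 provides $p_\sigma\in M_\sigma$ with $p_\sigma p_\tau=p_{\sigma\tau}$.

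For an inhomogeneous cochain $b\in\ell^\infty(\Gamma^n,E)$, put
$$Rb(\sigma_1,\dots,\sigma_n)=\int\!\cdots\!\int b(x_1,\dots,x_n)\,dp_{\sigma_n}(x_n)\cdots dp_{\sigma_1}(x_1).$$
The means are applied in the weak\* sense, with $x_n$ innermost. Clearly $\|R\|\le1$ and $R\phi^*=\mathrm{id}$. Now apply $R$ to
$$db(x_1,\dots,x_{n+1})=\phi(x_1)b(x_2,\dots,x_{n+1})+\sum_{i=1}^n(-1)^ib(\dots,x_ix_{i+1},\dots)+(-1)^{n+1}b(x_1,\dots,x_n).$$
The first term gives $\sigma_1Rb(\sigma_2,\dots,\sigma_{n+1})$, and the last gives $(-1)^{n+1}Rb(\sigma_1,\dots,\sigma_n)$. In the $i$-th middle term, the two adjacent means combine into $p_{\sigma_i}p_{\sigma_{i+1}}=p_{\sigma_i\sigma_{i+1}}$, by the definition of the product. No means are interchanged. Hence $Rd=dR$. ∎

For example, $F_8$ surjects onto the fundamental group of a product of two closed surfaces of genus two. So Theorem 2.2 already gives $H^4_b(F_8;\mathbb R)\ne0$.

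## 3. Conventions

**Measure spaces.** All measure spaces are standard Borel and $\sigma$-finite. If $\alpha:T\to W$ is a countable-to-one Borel map to a measure space, $T$ carries the *lifted* measure class: a Borel set $B$ is null if and only if $\alpha(B)$ is null. By the Lusin–Novikov theorem, $T$ is a countable disjoint union of Borel sets on which $\alpha$ is injective. We call such sets *sheets*. In particular, $\alpha$ has a Borel section over its image.

**Coefficients.** A *coefficient $G$-module* is the dual $E$ of a separable Banach space $E_\flat$ with a continuous isometric $G$-action. The space $L^\infty(T,E)$ consists of classes of bounded weak\* measurable maps, and integrals are weak\* integrals. Writing $\mathcal B$ for bounded operators, we have isometric identifications $L^\infty(T,E)=L^1(T,E_\flat)^*$ and
$$L^\infty(T\times W,E)=\mathcal B\big(L^1(T,E_\flat),L^\infty(W)\big).\tag{3.1}$$

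For a nonsingular $G$-space $X$, the complex
$$A^n(X)=L^\infty(G^{n+1}\times X,E)^G$$
with the homogeneous differential computes $H^\bullet_{cb}(G;L^\infty(X,E))$ isometrically. The identification is induced by the inclusion of continuous cochains [Mo, §§2.3 and 7.5].

**Groupoids.** A *discrete measured groupoid* is a Borel groupoid $\mathcal G$ with countable fibres $\mathcal G^y=t^{-1}(y)$, together with a measure class on its unit space for which saturations of null sets are null. The product $\gamma\gamma'$ is defined when $s\gamma=t\gamma'$. On the space $\mathcal G^{(n)}$ of composable $n$-tuples, all vertex maps give the same lifted class.

A *bisection* is a Borel section $\sigma$ of $t$ such that $\bar\sigma=s\circ\sigma$ is bijective. Bisections form a group under $(\sigma\tau)(y)=\sigma(y)\tau(\bar\sigma y)$. Countably many of them cover $\mathcal G$. Indeed, partition $\mathcal G$ into countably many Borel sets $B$ on which $s$ and $t$ are injective, and such that either $s=t$ on $B$ or $s(B)\cap t(B)=\emptyset$. Then complete $B$, respectively $B\cup B^{-1}$, by units.

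The cohomology $H^\bullet_{mb}(\mathcal G;\pi^*E)$ is that of the essentially bounded $E$-valued functions $c(\gamma_0,\dots,\gamma_n)$ of arrows with a common target that satisfy
$$c(\gamma\gamma_0,\dots,\gamma\gamma_n)=\pi(\gamma)c(\gamma_0,\dots,\gamma_n)\quad\text{a.e.}$$
For $E=\mathbb R$ this is the definition in [HS]. The substitution $b(\gamma_1,\dots,\gamma_n)=c(t\gamma_1,\gamma_1,\gamma_1\gamma_2,\dots)$ identifies this complex isometrically with $L^\infty(\mathcal G^{(\bullet)},E)$. The differential is then the inhomogeneous one of Section 2, with $\pi(\gamma_1)$ acting in the first term. In degree zero it is $db(\gamma)=\pi(\gamma)b(s\gamma)-b(t\gamma)$.

**The Mackey range.** Mackey's point realization theorem [Ma] gives a nonsingular $G$-space $X$ and an a.e. equivariant map $q:\Omega\to X$. This map carries the measure class of $\Omega$ to that of $X$, and $q^*L^\infty(X)=L^\infty(\Omega)^{\mathcal G}$.

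By Fubini's theorem, $g\,q(g,y)$ is essentially independent of $g$. Call it $\theta(y)$. After discarding an invariant null subset of $Y$, we may therefore assume that
$$q(g,y)=g^{-1}\theta(y),\qquad\theta(t\gamma)=\pi(\gamma)\theta(s\gamma)\quad\text{for all }\gamma.$$
By (3.1), for every measure space $T$,
$$(\mathrm{id}\times q)^*L^\infty(T\times X,E)=L^\infty(T\times\Omega,E)^{\mathcal G},\tag{3.2}$$
where $\mathcal G$ acts on $\Omega$ only, and trivially on $T$ and $E$.

## 4. A splitting theorem for groupoids

Let $\phi:\mathcal H\to\mathcal K$ be a Borel functor between discrete measured groupoids with unit spaces $W$ and $Z$. Let $\mathcal N$ be the subgroupoid of arrows sent to units. For $B\subset Z$, put $W_B=\{w\in W:\phi(w)\in B\}$. Assume:

* **(S1)** A Borel set $B$ is null if and only if $W_B$ is null. We may thus regard $L^\infty(Z)$ as a weak\* closed subalgebra of $L^\infty(W)$.
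* **(S2)** $\phi(\mathcal H^w)=\mathcal K^{\phi(w)}$ for all $w\in W$.
* **(S3)** $L^\infty(W)^{\mathcal N}=L^\infty(Z)$.

**Theorem 4.1.** *Let $\rho:\mathcal K\to G$ be a cocycle and $E$ a coefficient $G$-module. Then*
$$\phi^*:L^\infty(\mathcal K^{(\bullet)},E)\to L^\infty(\mathcal H^{(\bullet)},E)$$
*has a left inverse $R$ which is a cochain map of norm at most one.*

### Step 1. Means with parameters

A *mean* on $\mathcal H$ is a positive linear map $m:L^\infty(\mathcal H)\to L^\infty(W)$ such that
$$m(1)=1,\qquad m((f\circ t)F)=f\,m(F)\quad\text{for }f\in L^\infty(W).$$
We write $m(F)(w)=\int F(h)\,dm^w(h)$. This is only notation: no individual $m^w$ is asserted to exist. Two means *agree over* $D\subset W$ if $1_Dm=1_Dm'$. The means form a convex set, compact in the topology of pointwise weak\* convergence.

Let $\alpha:T\to W$ be a countable-to-one Borel map, and let $F(\xi,h)$ be an essentially bounded function on $\{(\xi,h):\alpha(\xi)=t(h)\}$. We define
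$$\int F(\xi,h)\,dm^{\alpha(\xi)}(h)\in L^\infty(T)$$
sheet by sheet. On a sheet $T_0$, the parameter $\xi$ is a function of $t(h)$. So $F$ becomes a function on $t^{-1}(\alpha T_0)$. Extend it by zero, apply $m$, and compose with $\alpha$. By $L^\infty(W)$-linearity, the results for two sheets agree a.e. on their intersection.

This operation is positive and unital. It extends to $E$-valued functions, with norm at most one, through the identification $L^\infty(\cdot,E)=\mathcal B(E_\flat,L^\infty(\cdot))$. It obeys three rules.

* **(M1)** It commutes with substitutions $\xi=j(\xi')$, for countable-to-one Borel maps $j:T'\to T$.
* **(M2)** Factors depending only on $\xi$ can be taken out of the integral. These may be bounded scalar functions, or Borel maps $u:T\to G$ acting on $E$.
* **(M3)** If $m(1_A)=1$, the integral depends only on the values of $F$ at $h\in A$.

Rule (M1) holds because $j$ maps a sheet for $\alpha j$ bijectively onto a sheet for $\alpha$. The scalar case of (M2) is $L^\infty(W)$-linearity on each sheet. Rule (M3) follows from positivity. For the remaining case of (M2), consider the identity
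$$\Big\langle\int F\,dm,\ v(\xi)\Big\rangle=\int\langle F,v(\xi)\rangle\,dm$$
for bounded Borel maps $v:T\to E_\flat$. It holds for constant $v$ by definition, and for countably valued $v$ by the scalar case. Since $E_\flat$ is separable, it holds for all $v$ by uniform approximation. Now take $v(\xi)=u(\xi)^{-1}v_0$.

Define the product of two means by
$$\int F\,d(mm')^w=\int\!\Big(\int F(hh')\,dm'^{\,s(h)}(h')\Big)dm^w(h).\tag{4.1}$$
The inner integral has parameter space $\mathcal H$, with $\alpha=s$. By (M2), $mm'$ is a mean.

Formula (4.1) remains valid when $F$ has a parameter $\xi$. Indeed, on a sheet $\xi$ is a function of $t(h)=t(hh')$, and (M1) applies. Both bracketings of a triple product therefore give the same iterated integral, so the product is associative. It is affine and continuous in $m$, because the inner integral does not involve $m$.

For $f\in L^\infty(W,E)$, put
$$U_mf(w)=\int\rho(\phi h)f(sh)\,dm^w(h).$$
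By (M1), (M2) and (4.1), we have $U_{mm'}=U_mU_{m'}$.

### Step 2. Lifting bisections

Let $Q$ be the group of bisections of $\mathcal K$. For $\sigma\in Q$, put
$$\mathcal H_\sigma=\{h:\phi(h)=\sigma(\phi(th))\},\qquad M_\sigma=\{m:m(1_{\mathcal H_\sigma})=1\}.$$
Then $\mathcal H_e=\mathcal N$, and $M_e$ is compact and convex. Since $\mathcal H_\sigma\mathcal H_\tau\subset\mathcal H_{\sigma\tau}$, we have $M_\sigma M_\tau\subset M_{\sigma\tau}$.

By (S2) and Lusin–Novikov, there is a Borel choice of lifts $\ell(w,k)\in\mathcal H^w$ of the arrows $k\in\mathcal K^{\phi(w)}$. The formula
$$m_\sigma(F)(w)=F\big(\ell(w,\sigma(\phi w))\big)$$
defines an element of $M_\sigma$, so $M_\sigma$ is non-empty. Next, put
$$J=\{m\in M_e:\ m(f\circ s)\in L^\infty(Z)\text{ for all }f\in L^\infty(W)\}.$$
Every $m\in M_e$ satisfies $m(f\circ s)=f$ for $f\in L^\infty(Z)$. Hence $J$ is a left ideal of $M_e$.

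*The ideal $J$ is non-empty.* Let $D_1,\dots,D_r$ be a finite Borel partition of $W$. By (S3), the $\mathcal N$-saturation of $D_i$ agrees a.e. with some $W_{B_i}$. The sets $B_i'=B_i\setminus\bigcup_{j<i}B_j$ partition $Z$ up to a null set.

For a.e. $w\in W_{B_i'}$, choose in a Borel way an arrow $\eta(w)\in\mathcal N^w$ with source in $D_i$. The mean $F\mapsto F\circ\eta$ lies in $M_e$ and sends $1_{D_i}\circ s$ to $1_{B_i'}$. Thus the closed set
$$\{m\in M_e:m(1_{D_i}\circ s)\in L^\infty(Z)\text{ for all }i\}$$
is non-empty. These sets decrease when the partition is refined, so by compactness they have a common point. Simple functions are norm dense in $L^\infty(W)$, so that point lies in $J$.

Lemma 2.1 now gives $p\in J$ such that the means $p_\sigma=pm_\sigma p\in M_\sigma$ satisfy
$$p_e=p,\qquad p_\sigma p_\tau=p_{\sigma\tau}.\tag{4.2}$$
They have three further properties.

1. $U_p$ maps $L^\infty(W,E)$ into $L^\infty(Z,E)$ and commutes with multiplication by each $1_{W_B}$. This follows by pairing with $E_\flat$, since $p\in J$ and $p$ is concentrated on $\mathcal N$, where $\rho\phi=e$.
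2. For $f\in L^\infty(Z,E)$, we have $U_{p_\sigma}f(z)=\rho(\sigma(z))f(\bar\sigma z)$. This follows from (M3).
3. If $\sigma=\tau$ on a Borel set $B$, then $p_\sigma$ and $p_\tau$ agree over $W_B$. Indeed, $m_\sigma$ and $m_\tau$ agree over $W_B$, hence so do $m_\sigma p$ and $m_\tau p$. Left multiplication by $p$ preserves this agreement, because $W_B$ is $\mathcal N$-invariant.

### Step 3. The retraction

For $b\in L^\infty(\mathcal H^{(n)},E)$ and $\underline\sigma\in Q^n$, define $[\underline\sigma;b]\in L^\infty(W,E)$ by
$$[\underline\sigma;b](w)=\int\!\cdots\!\int b(h_1,\dots,h_n)\,dp_{\sigma_n}^{\,s(h_{n-1})}(h_n)\cdots dp^{\,w}_{\sigma_1}(h_1).$$
For $z\in Z$, put $z_0=z$, $z_i=\bar\sigma_i(z_{i-1})$, and
$$\underline\sigma(z)=(\sigma_1(z_0),\dots,\sigma_n(z_{n-1}))\in\mathcal K^{(n)}.$$
Using property 1, we wish to define
$$Rb(\underline\sigma(z))=\big(U_p[\underline\sigma;b]\big)(z).\tag{4.3}$$
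For $n=0$ this means $Rb=U_pb$.

To check consistency, suppose that $\underline\sigma(z)=\underline\tau(z)$ for all $z$ in a Borel set $B$. Put $B_i=\{z_i:z\in B\}$, so that $\sigma_i=\tau_i$ on $B_{i-1}$. Let $b_i$ and $b_i'$ be the functions on $\mathcal H^{(i)}$ obtained by integrating out the last $n-i$ variables, using $\underline\sigma$ and $\underline\tau$ respectively.

We claim that $b_i=b_i'$ a.e. on the tuples whose last vertex lies in $W_{B_i}$. This is trivial for $i=n$. By property 3, the means $p_{\sigma_i}$ and $p_{\tau_i}$ agree over $W_{B_{i-1}}$. Moreover, every arrow of $\mathcal H_{\sigma_i}$ with target in $W_{B_{i-1}}$ has source in $W_{B_i}$. By (M2) and (M3), the claim for $i$ therefore implies the claim for $i-1$.

The case $i=0$ and property 1 show that the two prescriptions (4.3) agree a.e. on $B$. Countably many of the sets $\underline\sigma(Z)$ cover $\mathcal K^{(n)}$. Hence there is a unique $Rb\in L^\infty(\mathcal K^{(n)},E)$ satisfying (4.3) a.e. for each $\underline\sigma$. The map $R$ is linear and has norm at most one.

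By (M3), $[\underline\sigma;\phi^*c](w)=c(\underline\sigma(\phi w))$. Since $U_p$ fixes $L^\infty(Z,E)$, we get $R\phi^*=\mathrm{id}$.

Finally, (M1), (M2), (4.1) and (4.2) give
$$\begin{aligned}[\sigma_1,\dots,\sigma_{n+1};db]={}&U_{p_{\sigma_1}}[\sigma_2,\dots,\sigma_{n+1};b]+\sum_{i=1}^n(-1)^i[\dots,\sigma_i\sigma_{i+1},\dots;b]\\&+(-1)^{n+1}[\sigma_1,\dots,\sigma_n;b].\end{aligned}$$
Apply $U_p$, which commutes with $U_{p_{\sigma_1}}$ by (4.2). By property 2, the result is $R(db)(\underline\sigma(z))=d(Rb)(\underline\sigma(z))$. This proves Theorem 4.1. ∎

## 5. The induction map, and proofs of (b) and (c)

Fix a cocycle $\pi:\mathcal G\to G$. We use two $\mathcal G$-spaces $S$ fibred over $Y$. One is $\mathcal G$, with counting measure on the fibres $\mathcal G^y$. The other is $\Omega=G\times Y$, with Haar measure on the fibres.

Let $C^n(S)$ be the space of essentially bounded $E$-valued functions of $n+1$ points in a common fibre such that $F(\gamma\underline a)=\pi(\gamma)F(\underline a)$ a.e. We give it the homogeneous differential. Thus $C^\bullet(\mathcal G)$ computes $H^\bullet_{mb}(\mathcal G;\pi^*E)$.

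### 5.1. Transfer

Let $X$ be a nonsingular $G$-space. A *morphism* $(\pi,\theta):\mathcal G\to G\ltimes X$ consists of $\pi$ and a Borel map $\theta:Y\to X$ such that $\theta(t\gamma)=\pi(\gamma)\theta(s\gamma)$, and such that preimages of $G$-invariant null Borel sets are null. The Mackey range is an example.

Every $f\in A^n(X)$ has a strictly equivariant representative bounded by $\|f\|$. Indeed, a change of variables and Fubini's theorem let us write
$$f(\underline g;x)=g_0f_0(g_0^{-1}g_1,\dots,g_0^{-1}g_n;g_0^{-1}x).$$
For two such representatives, the set of $x$ at which they differ on a non-null set of $\underline g$ is invariant and null. Therefore
$$\theta^\sharp f(\underline g;y)=f(\underline g;\theta y)$$
defines a cochain map $\theta^\sharp:A^\bullet(X)\to C^\bullet(\Omega)$ of norm at most one.

**Lemma 5.1.** *If $X$ is the Mackey range, $\theta^\sharp$ is an isometric isomorphism of complexes.*

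*Proof.* For $F\in C^n(\Omega)$, define $\tilde F(\underline g;u,y)=u^{-1}F(u\underline g;y)$ on $G^{n+1}\times\Omega$. Then $\|\tilde F\|=\|F\|$, and $\tilde F$ is invariant under the action of $\mathcal G$ on $(u,y)$. By (3.2), $\tilde F=f\circ(\mathrm{id}\times q)$ for a unique $f$.

The identity $\tilde F(k\underline g;uk^{-1},y)=k\tilde F(\underline g;u,y)$ shows that $f\in A^n(X)$. On the other hand, every $f\in A^n(X)$ satisfies $\widetilde{\theta^\sharp f}=f\circ(\mathrm{id}\times q)$. So $F\mapsto f$ is an isometric inverse of $\theta^\sharp$. ∎

### 5.2. Averaging

Let $S,S'\in\{\mathcal G,\Omega\}$. A *kernel* $\kappa$ from $S$ to $S'$ assigns to each $a\in S^y$, in a Borel way, an absolutely continuous probability measure $\kappa^a$ on $S'^y$. Put
$$\kappa^*F(a_0,\dots,a_n)=F(\kappa^{a_0},\dots,\kappa^{a_n}),$$
where a measure in an argument denotes ordinary integration in that argument. This operator is weak\* continuous, has norm at most one, and commutes with $d$.

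A sequence of kernels $(\kappa_j)$ is *asymptotically equivariant* if $\|\gamma\kappa_j^a-\kappa_j^{\gamma a}\|\to0$ in total variation for a.e. $(\gamma,a)$. Amenability of the skew product, in Reiter's form [AR, §3.2], means that such a sequence exists from $\Omega$ to $\mathcal G$.

Below, $\lim_j$ denotes the pointwise weak\* limit along a fixed free ultrafilter.

**Lemma 5.2.** *If $(\kappa_j)$ is asymptotically equivariant, then $\lim_j\kappa_j^*$ is a cochain map $C^\bullet(S')\to C^\bullet(S)$ of norm at most one. Any two such maps are homotopic. If $S=S'$, they are homotopic to the identity.*

*Proof.* Given two such sequences, define the prism operators
$$h_jF(a_0,\dots,a_{n-1})=\sum_{i=0}^{n-1}(-1)^iF(\kappa_j^{a_0},\dots,\kappa_j^{a_i},\kappa_j'^{\,a_i},\dots,\kappa_j'^{\,a_{n-1}}).$$
They have norm at most $n$ and satisfy $dh_j+h_jd=\kappa_j'^*-\kappa_j^*$.

Let $\Delta F(\gamma,\underline a)=F(\gamma\underline a)-\pi(\gamma)F(\underline a)$. If $\Delta F=0$, then $\Delta\kappa_j^*F$ and $\Delta h_jF$ are bounded pointwise by a constant times
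$$\sum_i\big(\|\gamma\kappa_j^{a_i}-\kappa_j^{\gamma a_i}\|+\|\gamma\kappa_j'^{\,a_i}-\kappa_j'^{\,\gamma a_i}\|\big).$$
By dominated convergence, they tend to zero weak\*. Both $\Delta$ and $d$ are weak\* continuous. So the limit operators preserve invariants and satisfy the same identities.

If $S=S'$, the argument also works with $\kappa_j^a=\delta_a$. The prism formula is still defined on a.e. classes, because in each term every $a_i$ occurs at most once as an unaveraged argument. ∎

Fix an absolutely continuous probability measure $\beta$ on $G$. Then $\lambda^\gamma=\pi(\gamma)\beta$ is an equivariant kernel from $\mathcal G$ to $\Omega$. For a morphism $(\pi,\theta)$, define $(\pi,\theta)^*=\lambda^*\theta^\sharp$. Explicitly, for $\gamma_0,\dots,\gamma_n\in\mathcal G^y$,
$$(\pi,\theta)^*f(\gamma_0,\dots,\gamma_n)=\int f(\pi(\gamma_0)v_0,\dots,\pi(\gamma_n)v_n;\theta y)\,d\beta^{n+1}(\underline v).\tag{5.1}$$
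By Lemma 5.2, the induced map in cohomology does not depend on $\beta$.

**The map $I$ of Theorem A is $(\pi,\theta)^*$ for the Mackey range.** For harmonic cocycles on a transverse system, (5.1) reduces to the formula of [HS, §6.4].

Formula (5.1) is compatible with precomposition by nonsingular functors $\mathcal H\to\mathcal G$, and with postcomposition by nonsingular $G$-maps $X\to X_1$. It is also compatible with conjugation, as follows.

**Lemma 5.3.** *Let $u:Y\to G$ be Borel. Put $\pi^u(\gamma)=u(t\gamma)\pi(\gamma)u(s\gamma)^{-1}$ and $\theta^u(y)=u(y)\theta(y)$. Then, in cohomology,*
$$(\pi^u,\theta^u)^*=u_*\circ(\pi,\theta)^*,$$
*where $u_*$ is the isometric isomorphism of complexes that multiplies the values over $y$ by $u(y)$.*

*Proof.* By strict equivariance of $f$, formula (5.1) gives $(\pi^u,\theta^u)^*=u_*\kappa^*\theta^\sharp$, where $\kappa^\gamma=\pi(\gamma)u(s\gamma)^{-1}\beta$. This kernel is equivariant, so Lemma 5.2 applies. ∎

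### 5.3. Proof of Theorem A(b)

Let $(\kappa_j)$ be an asymptotically equivariant sequence from $\Omega$ to $\mathcal G$, and put $K=\lim_j\kappa_j^*$. Since $\lambda^*$ is weak\* continuous,
$$\lambda^*K=\lim_j\lambda^*\kappa_j^*,\qquad K\lambda^*=\lim_j\kappa_j^*\lambda^*.$$
These maps come from the composite kernels
$$\gamma\mapsto\int\kappa_j^a\,d\lambda^\gamma(a),\qquad a\mapsto\sum_\gamma\kappa_j^a(\gamma)\lambda^\gamma.$$
Both sequences are asymptotically equivariant, the first by dominated convergence. By Lemma 5.2, $K$ and $\lambda^*$ induce mutually inverse maps in cohomology, each of norm at most one. Lemma 5.1 completes the proof. ∎

### 5.4. Proof of Theorem A(c)

Here $\mathcal G=\{(g,y):y,gy\in Y\}$ and $\pi(g,y)=g$, and $\theta$ is the inclusion. The map $q(g,y)=g^{-1}y$ is a countable-to-one $G$-equivariant surjection $\Omega\to X$. Its fibres are exactly the $\mathcal G$-orbits.

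Lift the measure class of $X$ to $\Omega$. The lifted class is invariant under right translation in $G$. Averaging a probability measure in this class over these translations shows that it is the product of the Haar class and a unique class $\nu$ on $Y$. We call $\nu$ the *transverse measure class*. In the setting of [HS], it is the class of the Palm measure, by the Campbell formula.

A Borel set $B\subset Y$ is null exactly when $q(G\times B)=GB$ is null. Hence $\nu$ is quasi-invariant. Since the fibres of $q$ are the orbits and $q$ has a Borel section, $X$ is the Mackey range.

Choose a Borel map $c:X\to G$ with $c(x)x\in Y$. To $(g,y)\in\Omega$, with $x=g^{-1}y$, assign the arrow
$$\big(g\,c(x)^{-1},\ c(x)x\big)\in\mathcal G^y.$$
This assignment is $\mathcal G$-equivariant, because $x$ is constant along orbits. Its Dirac masses form an equivariant kernel from $\Omega$ to $\mathcal G$, so (b) applies. ∎

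## 6. Proof of Theorem A(a)

Let $\pi:\mathcal G\to G$ be arbitrary, with Mackey range $(X,\mu)$ and maps $q,\theta$ as in Section 3.

**Replacing $G$ by a discrete groupoid.** Choose a pmp $G$-space $(X',\mu')$ with a subset $Y'$ as in (c). For example, let $X'$ be the space of non-empty locally finite subsets $P\subset G$, with action $g\cdot P=Pg^{-1}$. Let $\mu'$ be the law of the support of a Poisson process with right Haar intensity, conditioned to be non-empty. For $Y'=\{P:e\in P\}$, the hitting time set of $P$ is $P$ itself.

Let $(\mathcal L,\nu')$ be the transverse groupoid of $Y'$, and let $\rho:\mathcal L\to G$ be its natural cocycle.

The subset $Z=X\times Y'$ of the diagonal $G$-space $X\times X'$ also satisfies the hypothesis of (c). Its transverse class is $\mu\otimes\nu'$, since $(g,x,y')\mapsto(g,g^{-1}x,y')$ preserves the product class. Its transverse groupoid $\mathcal K$ has arrows
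$$(x,l):(x,sl)\longrightarrow(\rho(l)x,tl)\qquad(x\in X,\ l\in\mathcal L).$$
We write $\rho$ for its natural cocycle too. By (c), we have an isometric isomorphism
$$I_{\mathcal K}:H^n_{cb}(G;L^\infty(X\times X',E))\to H^n_{mb}(\mathcal K;\rho^*E).$$
Let $r:X\times X'\to X$ be the projection. Since $\mu'$ is invariant, integration over $X'$ gives a left inverse $r_!$ of $r^*$, of norm at most one.

**A groupoid over both $\mathcal G$ and $\mathcal K$.** Give $W=G\times Y\times Y'$ the product class. Let $\mathcal H$ be the groupoid on $W$ with arrows
$$(g,\gamma,l):(g,s\gamma,sl)\longrightarrow(\pi(\gamma)g\rho(l)^{-1},t\gamma,tl),$$
composed by multiplying the $\mathcal G$- and $\mathcal L$-components. A pair of bisections of $\mathcal G$ and $\mathcal L$ acts nonsingularly on $Y\times Y'$, and by two-sided translations on the fibres $G$. By Fubini's theorem, $\mathcal H$ is therefore a discrete measured groupoid.

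Let $\mathrm{pr}:\mathcal H\to\mathcal G$ be the projection. Define a functor $\phi:\mathcal H\to\mathcal K$ by
$$\phi(g,y,y')=(g^{-1}\theta(y),y'),\qquad\phi(g,\gamma,l)=(g^{-1}\theta(s\gamma),l).$$
It respects targets because $\theta(t\gamma)=\pi(\gamma)\theta(s\gamma)$. We check the hypotheses of Theorem 4.1.

* On units, $\phi=q\times\mathrm{id}$. This gives (S1).
* An arrow $(x,l)$ with target $\phi(g,y,y')$ lifts to $(g\rho(l),1_y,l)$, whose target is $(g,y,y')$. This gives (S2).
* The kernel $\mathcal N$ consists of the arrows for which $l$ is a unit. It acts by the skew product on $G\times Y$ and trivially on $Y'$. So (S3) follows from (3.2).

Let $R$ be the left inverse of $\phi^*$ given by Theorem 4.1.

**Conclusion.** Put $u(g,y,y')=g^{-1}$. For $h=(g,\gamma,l)$ and $w\in W$, we have
$$u(th)\,\pi(\gamma)\,u(sh)^{-1}=\rho(l),\qquad u(w)\,\theta(\mathrm{pr}\,w)=r(\phi w).$$
Thus the morphisms $(\pi\circ\mathrm{pr},\theta\circ\mathrm{pr})$ and $(\rho\circ\phi,r\circ\phi)$ from $\mathcal H$ to $G\ltimes X$ are conjugate by $u$. By Lemma 5.3, in cohomology,
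$$u_*\circ\mathrm{pr}^*\circ I=\phi^*\circ I_{\mathcal K}\circ r^*.$$
Consequently
$$r_!\circ I_{\mathcal K}^{-1}\circ R\circ u_*\circ\mathrm{pr}^*$$
is a left inverse of $I$. Each factor has norm at most one, and so does $I$.

If $\mu$ can be chosen to be an invariant probability measure, integration against it splits the inclusion $E\to L^\infty(X,E)$ equivariantly. This gives the second assertion of (a). ∎

## 7. Proofs of the corollaries

**Proof of Corollary B.** Choose a countable subgroup $\Gamma\le H$ with dense image, and let $\pi:\Gamma\to G$ be the restricted homomorphism. Translation on $L^\infty(G)$ is weak\* continuous. So the $\Gamma$-invariant functions are constant, and the Mackey range is a point.

On continuous cochains, the prism formula of Lemma 5.2 also makes sense for the Dirac masses $\delta_{\pi(\gamma)}$. It shows that $I$ is the usual pullback $\pi^*$. By Theorem A(a), the composite
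$$H^n_{cb}(G;E)\to H^n_{cb}(H;E)\to H^n_b(\Gamma;E)$$
is a split isometric injection. Both arrows have norm at most one, so the first is a split isometric injection too. ∎

**Proof of Corollary C.** Write $n=2a+3b$ with $a,b\geq0$, and put $G_0=\mathrm{PSL}_2(\mathbb R)^a\times\mathrm{PSL}_2(\mathbb C)^b$. Let $\omega\in H^n_{cb}(G_0;\mathbb R)$ be the cup product of the hyperbolic area and volume classes of the factors. Its restriction to a product of torsion-free cocompact lattices pairs non-trivially with the fundamental class of the corresponding closed $n$-manifold. Hence $\|\omega\|>0$.

Let $\omega_1,\dots,\omega_k$ be the pullbacks of $\omega$ under the projections $G_0^k\to G_0$. Restricting to each factor gives
$$\Big\|\sum_i t_i\omega_i\Big\|\ge\|\omega\|\max_i|t_i|.$$
Every connected semisimple Lie group has a dense subgroup generated by two elements [Ku]. So there is a homomorphism $F_2\to G_0^k$ with dense image. By Corollary B, the pullbacks of the $\omega_i$ are linearly independent in $\overline H{}^n_b(F_2;\mathbb R)$. They are cup products of classes of degrees two and three, and $k$ is arbitrary.

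An acylindrically hyperbolic group $\Gamma$ contains a hyperbolically embedded subgroup $F_2\times K$ with $K$ finite [DGO, Theorem 6.14]. By [FPS, Corollary 2], for $n\ge2$, every bounded $n$-class of such a subgroup that vanishes in ordinary cohomology extends to $\Gamma$. Since $H^n(F_2\times K;\mathbb R)=0$, restriction maps $\overline H{}^n_b(\Gamma;\mathbb R)$ onto $\overline H{}^n_b(F_2\times K;\mathbb R)\cong\overline H{}^n_b(F_2;\mathbb R)$.

Finally, for a countable group, $\overline H{}^n_b$ is a Banach space of cardinality at most the continuum. If it is infinite-dimensional, its dimension is the continuum. ∎

**Proof of Corollary D.** We use two known results.

* By Gaboriau [Ga], an ergodic treeable non-hyperfinite pmp relation has cost $c>1$. Its restriction to a set $A$ of positive measure is treeable, of normalized cost $1+(c-1)/\nu(A)$.
* By Hjorth [Hj], an ergodic treeable pmp relation of cost $k\in\{2,3,\dots,\infty\}$ is generated by a free action of $F_k$.

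We can therefore choose $A$ such that $\mathcal R|_A$ is generated by a free pmp action of some $F_k$ with $k\ge2$. After discarding an invariant null set, choose a Borel retraction $\theta:Y\to A$ with $\theta(y)\,\mathcal R\,y$. The equation $\theta(y)=\pi(y,y')\theta(y')$ defines a cocycle $\pi:\mathcal R\to F_k$.

The fibres of $(g,y)\mapsto g^{-1}\theta(y)$ are the orbits of the skew product, so the Mackey range is $A$. By Theorem A, $H^n_b(F_k;\mathbb R)$ embeds in $H^n_{mb}(\mathcal R;\mathbb R)$. Now apply Corollary C.

The transverse groupoid of a free ergodic integrable transverse $\mathrm{PSL}_2(\mathbb R)$-system is an ergodic equivalence relation with a finite invariant measure. Cross section relations of free pmp actions of this group are treeable [CGMT]. If the relation were hyperfinite, Theorem A(b) with trivial target group would give $H^2_{mb}=0$. But the area class gives a non-zero element of $H^2_{mb}$ by Theorem A(a). So the first assertion applies. ∎
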